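# One edge beyond the Turán number can give only one quadrilateral

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Simonovits conjectured that, for large $n$, every $n$-vertex graph with $\mathrm{ex}(n,C_4)+1$ edges contains at least two 4-cycles, and in fact at least $(1+o(1))\sqrt n$. We disprove both statements. To do so we prove the conjecture of He, Ma and Yang that $\mathrm{ex}(q^2+q+2,C_4)=\frac12q(q+1)^2+2$ for large $q=2^k$. We also determine $\mathrm{ex}(q^2+q+1-i,C_4)$ for $i=1,2,3$ and all large prime powers $q$, and we prove an asymptotically sharp stability theorem.

## 1. Introduction

Let $\mathrm{ex}(n,C_4)$ be the maximum number of edges in an $n$-vertex graph with no 4-cycle. Let $h(n)$ be the minimum number of 4-cycles in an $n$-vertex graph with $\mathrm{ex}(n,C_4)+1$ edges. Erdős and Simonovits [7] conjectured that $h(n)\ge(1+o(1))\sqrt n$. Even the weakest form of their conjecture, that $h(n)\ge2$ for all large $n$, has remained open (see [5, 10]).

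### Previous results

Put $E_q=\frac12q(q+1)^2$.

* Polarity graphs [2, 6] give $\mathrm{ex}(q^2+q+1,C_4)\ge E_q$ for prime powers $q$. Füredi [9] proved equality for $q>13$.
* Lazebnik asked whether deleting a vertex of degree $q$ from such a graph leaves an extremal graph. Firke, Kosek, Nash and Williford [8] proved this for even $q$.
* Ma and Yang [11] obtained asymptotic results below $q^2+q+1$. Their bound above $q^2+q+1$ gives $\mathrm{ex}(q^2+q+2,C_4)\le E_q+q+1$ for large $q$.
* He, Ma and Yang (see [10]) proved that $h(q^2+q+1)=q-1$ for large $q=2^k$, in agreement with the Erdős–Simonovits conjecture. For even $q$ they proved that a $C_4$-free graph with $q^2+q+1$ vertices and at least $E_q-(\frac12-o(1))q$ edges lies in a polarity graph.
* He, Ma and Yang also conjectured that $\mathrm{ex}(q^2+q+2,C_4)=E_q+2$ for large $q=2^k$, and observed that this would refute the Erdős–Simonovits conjecture (Conjecture 10.2 and Proposition 10.3 of the preprint of [10]; see [13]). It was known that $h(n)=1$ for $6\le n\le11$ and $n=22$ (see [13]).

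### New results

Call $q$ *admissible* if $4\mid q$ and $q+1$ is not a square. For a prime power $q>8$, the number $q+1$ is never a square. In particular, $2^k$ is admissible for $k\ge4$.

**Theorem 1.** For all large admissible $q$, we have $\mathrm{ex}(q^2+q+2,C_4)\le E_q+2$. For all large $q=2^k$,
$$\mathrm{ex}(q^2+q+2,C_4)=E_q+2\qquad\text{and}\qquad h(q^2+q+2)=1.$$

**Theorem 2.** For all large prime powers $q$,
$$\mathrm{ex}(q^2+q+1-i,\,C_4)=\begin{cases}E_q-q,&i=1,\\E_q-2q,&i=2,\\E_q-3q+1,&i=3.\end{cases}$$

The case $i=1$ with $q$ even is the result of [8]. The other cases are new.

**Theorem 3.** Fix $\varepsilon>0$. For all large admissible $q$, every $C_4$-free graph with $q^2+q+1$ vertices and at least $E_q-(1-\varepsilon)q$ edges is a subgraph of a polarity graph of a plane of order $q$.

For $q=2^k$ the conclusion fails at $E_q-q+1$ edges [10], so Theorem 3 is asymptotically sharp.

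### Method

Dybizbański, Dzido and Radziszowski [4] determined the bipartite Zarankiewicz numbers $z(q^2+q+1-i)$ for $i\le3$. They delete a densest small configuration from a projective plane, and prove optimality by counting 2-paths with ends in a selected set. We adapt this scheme to general graphs: Lemma 4 is a weighted form of their count, and (6) is the analogue of their deletion formula.

The main new ingredient is a converse, Theorem 10. Every near-extremal graph comes, up to $o(q)$ edges, from an exactly regular structure by deletions and vertex splittings. This structure need not be a plane.

We use deficiencies as in [10, 11]. Recovering missing lines as cliques goes back to Bruck [3] and Metsch [12]. The trace arguments follow the approach of [1, 6].

## 2. Counting identities

Throughout, $q$ is large, and implied constants depend only on the constants in the hypotheses.

A *looped graph* is given by a symmetric $0/1$ matrix $A$ indexed by a set $V$. Put $N(v)=\{u:A_{uv}=1\}$ and $d(v)=|N(v)|$, so a loop contributes 1 to the degree. Call the graph *linear* if distinct vertices have at most one common neighbour. Equivalently, $A$ has no $2\times2$ all-ones submatrix. A loopless graph is linear exactly when it is $C_4$-free. In a linear graph, distinct looped vertices are nonadjacent, and no looped vertex lies in a triangle.

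For a function $g$ on $V$, write $g(X)=\sum_{x\in X}g(x)$.

**Lemma 4.** In a linear graph, let $g:V\to[0,k]$ and $t\ge2k>0$. At most $2g(V)^2/t^2$ vertices $v$ satisfy $g(N(v))\ge t$.

*Proof.* For such a vertex $v$, the sum of $g(x)g(y)$ over ordered pairs of distinct $x,y\in N(v)$ is at least $t(t-k)\ge t^2/2$. Each pair occurs for at most one $v$. ∎

For a linear graph on $n=q^2+q+1+r$ vertices, define
$$f(v)=q+1-d(v),\qquad\phi=f(V),\qquad\sigma(v)=f(N(v)).$$
Let $M$ be the simple graph joining distinct vertices that have no common neighbour. We also write $M$ for its adjacency matrix, $M(v)$ for the neighbourhood of $v$ in it, and $m(v)=|M(v)|$. With $B=M+\operatorname{diag}(f)$ and $J$ the all-ones matrix,
$$A^2=J+qI-B.\tag{1}$$
Taking row sums gives
$$m(v)=r+qf(v)+\sigma(v).\tag{2}$$

If $u,v$ are adjacent, then $N(u)\cap M(v)=\emptyset$. If they are nonadjacent, there are $d(u)-|N(u)\cap M(v)|$ walks of length 3 from $u$ to $v$. By symmetry,
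$$|N(u)\cap M(v)|+f(u)=|N(v)\cap M(u)|+f(v)\qquad\text{if }A_{uv}=0.\tag{3}$$

Put $\beta(x,y)=r+\sigma(x)+\sigma(y)+f(x)f(y)$. Expanding $A(A^2)A=A^2A^2$ by (1) gives
$$ABA+B^2=qB+dd^{\mathsf T}-JA^2+BJ.$$
Here $(JA^2)_{xy}=(q+1)d(y)-\sigma(y)$ and $(BJ)_{xy}=r+(q+1)f(x)+\sigma(x)$. Therefore
$$(ABA+B^2)_{xy}=qB_{xy}+\beta(x,y).\tag{4}$$

**Lemma 5.** Suppose $f\ge0$.

(a) For $x\ne y$, we have $|M(x)\cap M(y)|\le q+\beta(x,y)$. If $x,y$ have a common neighbour, the bound improves to $\beta(x,y)$.

(b) If $v,w$ are nonadjacent and $v,y,x,w$ is a walk, then $|N(v)\cap M(w)|\le\beta(v,x)$.

(c) If $v\ne w$ are both looped, then $|N(v)\cap M(w)|+|N(w)\cap M(v)|\le q+1+\beta(v,w)$.

*Proof.* All entries of $B$ are nonnegative, so (a) follows from (4). In (b), the vertices $v,x$ are distinct and have a common neighbour, so $B_{vx}=0$. Also $(ABA)_{vx}\ge|N(v)\cap M(w)|$, since $w\in N(x)$. In (c), the left side is at most $(ABA)_{vw}+1$, since $v\in N(v)$ and $w\in N(w)$. ∎

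Suppose $v,w$ are nonadjacent, possibly equal, and adding $vw$ destroys linearity. The resulting $2\times2$ all-ones submatrix contains one or two new entries. Accordingly,
$$\text{there is a walk }v,y,x,w,\quad\text{or}\quad v\ne w\text{ and both are looped}.\tag{5}$$

## 3. Completion to a regular graph

Call a linear graph *tame* if
$$|r|=O(1),\qquad\phi=O(q),\qquad0\le f\le q/50.$$
In a tame graph, let $S=\{v:f(v)>0\}$. Call $v,w$, possibly equal, *partners* if both $|N(v)\cap M(w)|$ and $|N(w)\cap M(v)|$ are at least $0.7q$. Partners are nonadjacent. By (3), $v,w$ are partners whenever one of these two numbers is at least $0.8q$.

**Lemma 6.** In a tame graph the following hold.

(a) There is $K=O(1)$ such that, if $|N(v)\cap S|\le q/10$ and $v$ has $t$ partners, then
$$|M(v)\setminus S|\le t(q+1)+(f(v)+K)^2.$$

(b) Only $O(1)$ pairs of partners contain a vertex outside $S$.

*Proof.* (a) The sets $N(p)\setminus\{v\}$, for $p\in N(v)$, are disjoint. So the nonnegative numbers $\sigma(p)-f(v)$, for $p\in N(v)$, sum to at most $\phi$. Also $|N(v)\setminus S|\ge0.88q$. By Markov's inequality and (2), there are $K=O(1)$ and $P\subseteq N(v)\setminus S$ with $|P|\ge0.8q$ and $m(p)\le f(v)+K$ for all $p\in P$.

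Let $X=M(v)\setminus S$. For $p\in P$ and $x\in X$ we have $v\in N(p)\cap M(x)$, so (3) gives $N(x)\cap M(p)\ne\emptyset$. Thus
$$X\subseteq\bigcup_{w\in M(p)}N(w)\qquad\text{for every }p\in P.$$

If $w$ is not a partner of $v$, then $w\notin M(p)$ for some $p\in P$. The cover for that $p$, together with linearity, gives $|N(w)\cap X|\le f(v)+K$. Now use the cover for any one fixed $p$. Each partner covers at most $q+1$ vertices of $X$. There are at most $f(v)+K$ other members, and each covers at most $f(v)+K$.

(b) If $w\notin S$ has a partner, then $r+\sigma(w)=m(w)\ge0.7q$. Lemma 4 with $g=f$ shows that there are $O(1)$ such $w$. Each has $m(w)\le r+\phi=O(q)$. Lemma 4 for the indicator of $M(w)$ then shows that it has $O(1)$ partners. ∎

**Lemma 7.** A tame graph with $f\le q/90$ can be turned into a tame graph with $|S|=O(q^{0.55})$ by deleting $o(q)$ edges and loops, and then adding edges, loops and $O(1)$ vertices.

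*Proof.* Define
$$\begin{aligned}Z_1&=\{v:f(v)>q^{0.45}\},\\Z_2&=\{v:|N(v)\cap Z_1|>q^{0.45}\},\\Z_3&=\{v:f(N(v)\setminus Z_1)>q^{0.9}\}.\end{aligned}$$
Then $|Z_1|=O(q^{0.55})$, and Lemma 4 gives $|Z_2|,|Z_3|=O(q^{0.2})$. Put $Z=Z_1\cup Z_2\cup Z_3$ and $R=V\setminus Z$.

A subscript $R$ refers to the graph induced on $R$, with the same $q$. We have
$$0\le f_R\le3q^{0.45},\qquad\sigma_R\le q^{0.9}+|Z|.$$
The second bound holds because a vertex of $R$ has at most one common neighbour with each vertex of $Z$.

Delete all edges and loops inside $Z$. By the usual count of 2-paths, there are $O(|Z|^{3/2})=o(q)$ of them. The graph remains tame. Now apply the following operations for as long as one of them is possible while preserving linearity.

* **(A)** Add an edge or loop inside the current set $S$, with at least one end in $R$.
* **(B)** Add a new vertex whose neighbourhood is a set $Q\subseteq S\cap R$ with $0.99q\le|Q|\le q+1$.

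Both operations preserve $0\le f\le q/50$ and decrease $\phi$. Operation (B) decreases $\phi$ by at least $0.97q$, so it occurs $O(1)$ times. The process therefore ends with a tame graph $G^*$, to which all notation now refers.

The set $Z^*=V(G^*)\setminus R$ has size $O(q^{0.55})$ and contains no edges or loops. Each vertex of $R$ gained at most $3q^{0.45}$ neighbours in $R$, so $\sigma_R$ grew by at most $9q^{0.9}$. Hence
$$0\le f_R\le3q^{0.45},\qquad\sigma_R=O(q^{0.9}),\qquad\beta_R\le O(q^{0.9}).$$
Note that a pair with no common neighbour in $G^*$ has none in any induced subgraph containing it.

**Claim 1.** No $v\in S\cap R$ has a partner $w\in S$.

Otherwise (5) holds, since (A) is unavailable. If $v\ne w$ are both looped, they both lie in $R$. Lemma 5(c) in $G^*[R]$ then gives $1.4q-o(q)\le q+o(q)$, which is false.

So there is a walk $v,y,x,w$. If $x\in Z^*$, then $y,w\in R$. Thus, after reversing and relabelling the walk if necessary, we have a walk $v,y,x,w$ between partners with $v,x\in R$.

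Consider $G^*[R\cup\{y,w\}]$. It has at most two vertices outside $R$. They keep all their neighbours, so their deficiencies are at most $q/50$. In this graph, therefore,
$$\beta(v,x)\le4q/50+o(q),\qquad|N(v)\cap M(w)|\ge0.7q-o(q).$$
This contradicts Lemma 5(b) and proves Claim 1.

Let $T$ be the set of vertices of $S\cap R$ with no partner. Claim 1 and Lemma 6(b) give $|(S\cap R)\setminus T|=O(1)$. The next claim therefore completes the proof.

**Claim 2.** $T=\emptyset$.

Suppose otherwise. For $v\in T$ we have $|N(v)\cap S|\le\sigma_R(v)+|Z^*|=o(q)$. Lemma 6(a) gives $|M(v)\setminus S|=O(q^{0.9})$. By (2), the set $X_v=M(v)\cap T$ has at least $q-O(q^{0.9})$ elements.

Call two distinct vertices of $T$ a *bad pair* if they have a common neighbour in $R$. By Lemma 5(a) in $G^*[R]$, a bad pair has $O(q^{0.9})$ common $M_R$-neighbours. So it lies in $O(q^{0.9})$ of the sets $X_v$. Since $|T|=O(q)$, averaging gives a vertex $v\in T$ such that $X_v$ contains $O(q^{1.9})$ bad pairs.

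Remove from $X_v$ the $O(q^{0.9})$ vertices lying in more than $q/4$ of these pairs. Any two remaining vertices have at least $|X_v|-q/2-2$ common $M_R$-neighbours, so they do not form a bad pair. We obtain a set $Q\subseteq X_v$ with no bad pair and with $q-o(q)\le|Q|\le q+1$.

Since (B) is unavailable, two distinct vertices $x,y\in Q$ have a common neighbour $z$, necessarily in $Z^*$. We have $N(z)\subseteq R$, and no two vertices of $N(z)$ have a common neighbour in $R$. Thus
$$(Q\cup N(z))\setminus\{x,y\}\subseteq M_R(x)\cap M_R(y).$$
Lemma 5(a) gives $|Q\cup N(z)|\le q+o(q)$. Consequently
$$|N(z)\cap M(v)|\ge|N(z)\cap Q|\ge d(z)-o(q)\ge0.8q.$$
So $z$ is a partner of $v$, a contradiction. ∎

**Lemma 8.** A tame graph with $|S|=O(q^{0.55})$ can be extended to a $(q+1)$-regular linear graph by adding edges and loops.

*Proof.* Suppose $S\ne\emptyset$. It suffices to add one edge or loop inside $S$ while preserving linearity, because the hypotheses then persist with the same constants.

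Let $t(v)$ be the number of partners of $v$. For $v\in S$, equation (2) and Lemma 6(a) give
$$t(v)(q+1)\ge r+qf(v)-|S|-(f(v)+K)^2.$$
Since $1\le f(v)\le q/50$, it follows that $t(v)\ge f(v)/2$. By Lemma 6(b), only $O(q^{0.55})$ vertices have a partner. Hence $\max f=O(q^{0.55})$.

Lemma 5(a) now gives $|M(x)\cap M(y)|=O(q^{1.1})$ for $x\ne y$. A common partner of $x,y$ has at least $1.4q-(q+1)\ge0.3q$ neighbours in this set. By Lemma 4, the vertices $x,y$ have $O(q^{0.2})$ common partners. Therefore
$$\sum_vt(v)(t(v)-1)=O(q^{1.1}\cdot q^{0.2}).$$
Cauchy–Schwarz over the vertices that have partners gives
$$\phi\le2\sum_vt(v)=O(q^{(0.55+1.3)/2})=o(q).$$
In particular, a vertex outside $S$ has $m\le r+\phi=o(q)$, so it has no partner.

Choose $w$ with $f(w)$ maximum. It has at least $f(w)/2$ partners, all in $S$. One of them, say $v$, has $f(v)\le2\phi/f(w)$. Then $\beta(v,x)\le r+4\phi=o(q)$ for every $x$. Lemma 5(b) and (c) exclude both alternatives in (5). So $vw$ can be added. ∎

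## 4. The structure theorem

In this section, $G$ is a simple $C_4$-free graph with $|r|\le C$ and $\phi\le Cq$, where $C$ is fixed. We make no assumption on individual degrees.

**Lemma 9.** By deleting a set $L$ of $O(1)$ vertices and then $O(1)$ edges, one can make $G$ tame with $f\le q/90$.

*Proof.* Summing (2) gives
$$\sum_vm(v)+\sum_vf(v)^2=rn+(2q+1)\phi.$$
Thus both sums on the left are $O(q^2)$. Also $|\phi|$, $\max|f|$ and the maximum degree are $O(q)$. It follows that
$$\|Bf\|_1\le\sum_vf(v)^2+\max|f|\sum_vm(v)=O(q^3).$$
By (1) and (2),
$$(q^2-q)f-\phi\mathbf1+Bf=(q^2I-A^2)f=(qI-A)(m-r\mathbf1).$$
The right side has $\ell_1$-norm $O(q^3)$. Hence $\|f\|_1=O(q)$.

Delete $L=\{v:f(v)>q/100\}$, a set of size $O(1)$. In the new graph, $f\le q/100+O(1)$ and $\|f\|_1=O(q)$. Put $f^+=\max(f,0)$. If $f(v)<0$, then (2) gives
$$f^+(N(v))\ge q|f(v)|-O(1).$$
So $|f(v)|=O(1)$, and Lemma 4 shows that there are $O(1)$ such vertices. Deleting $O(1)$ edges now makes $f\ge0$. ∎

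A *frame of excess $s$* is a $(q+1)$-regular linear looped graph $H$ on $q^2+q+1+s$ vertices. By (2), its graph $M$ is $s$-regular, so $s\ge0$. Let $\ell$ be the number of loops of $H$, and let $H^\circ$ be $H$ with its loops removed. If $Y\subseteq V(H)$ spans a total of $\lambda(Y)$ edges and loops, then
$$e(H^\circ-Y)=E_q+\frac{(s+1)(q+1)-\ell}{2}-|Y|(q+1)+\lambda(Y).\tag{6}$$

**Theorem 10.** There are a frame $H$ and a map $\pi:V(G)\to V(H)$ with the following properties. Put
$$Y=V(H)\setminus\pi(V(G)),\qquad j=|Y|,\qquad c=|V(G)|-|\pi(V(G))|.$$
Then $j,c=O(1)$, and $\pi$ maps all but $o(q)$ edges of $G$ injectively to edges of $H^\circ$. If $\mu$ edges of $H^\circ-Y$ are not images of edges of $G$, then
$$s=r+j-c,\qquad\phi=(j+c)q+\ell+2\mu+o(q).\tag{7}$$

*Proof.* Lemmas 9, 7 and 8 give a frame $H$ of excess $O(1)$ that contains $V(G)\setminus L$ and all but $o(q)$ edges of $G-L$. Let $G_0$ consist of the edges common to $G-L$ and $H$. Comparing degree sums shows that only $O(q)$ edges and loops of $H$ lie outside $G_0$. Let $\pi$ be the identity on $V(G)\setminus L$.

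Fix $z\in L$. Put $X=N_G(z)\setminus L$, and let $k_u=|N_H(u)\cap X|$ for $u\in V(H)$. Since $G$ is $C_4$-free, each $u$ has at most one $G_0$-neighbour in $X$. Hence
$$\sum_u(k_u-1)^+=O(q).$$
Choose $w$ with $k_w$ maximum, and set $\pi(z)=w$.

We claim that $|X\setminus N_H(w)|=O(q^{2/3})$. We may assume $|X|>q^{2/3}$. Counting 2-walks in $H$ between distinct vertices of $X$ gives
$$|X|(|X|-1-s)\le\sum_uk_u(k_u-1)=O(qk_w).$$
So $k_w=\Omega(q^{1/3})$. Next count 2-walks from $X\setminus N_H(w)$ to $X\cap N_H(w)$. Their middle vertices differ from $w$, so each has at most one neighbour in $N_H(w)$. Therefore
$$|X\setminus N_H(w)|\,(k_w-s)\le\sum_{u\ne w}(k_u-1)^+=O(q).$$
This proves the claim. Thus all but $o(q)$ edges of $G$ map to edges of $H$.

Let $W$ be the set of vertices in non-singleton fibres of $\pi$. Then $|W|=O(1)$, and only $O(1)$ vertices have two neighbours in $W$. Discard the edges inside $W$ and the edges joining those vertices to $W$. This discards $O(1)$ edges, and the remaining images are distinct and are not loops.

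So $e(G)=e(H^\circ-Y)-\mu+o(q)$. Now (7) follows from (6), from $\phi=(q+1)n-2e(G)$, and from counting vertices. ∎

## 5. Properties of frames

Frames of excess 0 are exactly the projective planes of order $q$ equipped with a polarity. Here $H^\circ$ is the polarity graph, and the loops are at the absolute points. We use two classical facts.

* Every frame of excess 0 has $\ell\ge q+1$, and hence $e(H^\circ)\le E_q$ (Baer [1]).
* For every prime power $q$, there is a frame of excess 0 with $\ell=q+1$ [2, 6].

**Lemma 11.** Fix $\varepsilon>0$. Let $H$ be a frame of excess $O(1)$, and let $Y\subseteq V(H)$ have size $O(1)$. Suppose a simple $C_4$-free graph $G$ on $V(H)\setminus Y$ contains all but at most $(1-\varepsilon)q$ edges of $H^\circ-Y$. Then $G\subseteq H^\circ-Y$.

*Proof.* Suppose $uv$ is an edge of $G$ but not of $H$. There are at least $q+1-s$ walks $u,a,b,v$ in $H$. In each of them $a\ne v$ and $b\ne u$, and each of $a,b$ determines the other.

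Discard the $O(1)$ walks that meet $Y$ or have $a=u$, $b=v$ or $a=b$. The remaining walks are paths. They are edge-disjoint, because a middle edge used in both directions would give $u,v$ two common neighbours. So one of these paths lies in $G$, and it forms a 4-cycle with $uv$. ∎

**Lemma 12.** Let $H$ have excess 0. Let $G$ be a simple $C_4$-free graph on $V(H)$ and one further vertex $z$, with $G-z\subseteq H^\circ$. Then $e(G)\le e(H^\circ)+2$.

*Proof.* Let $X=N_G(z)$. Let $D$ be the graph on $V(H)$ formed by the edges of $H^\circ$ missing from $G$. Suppose $|X|\ge e(D)+3$.

Each component $K$ of $D$ satisfies $|X\cap K|-e(D[K])\le1$, with equality only if $K\subseteq X$. So three components $K_1,K_2,K_3$ lie inside $X$.

Take $u\in K_a$ and $v\in K_b$ with $a\ne b$, and let $w$ be their common neighbour in $H$. The pairs $uw,vw$ cannot both be edges of $G$, since they would form a 4-cycle with $z$. If, say, $uw$ is not, then it is a loop or an edge of $D$. In that case $w\in K_a$, and so $vw\in E(G)$. Thus, for every such $u,v$, some edge of $G$ between $K_a$ and $K_b$ has $u$ or $v$ as an end.

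In particular, we can choose $u\in K_1$ and $v\in K_2$ that each have a $G$-neighbour in $K_3$. Applying the same statement to this pair gives one of them a second $G$-neighbour in $X$. This creates a 4-cycle through $z$. ∎

**Lemma 13.** Suppose $q$ is large and $q+1$ is not a square.

(a) In a frame of excess 1, either $\ell>\sqrt{q-1}$, or $\ell=2$ and the two looped vertices have no common neighbour.

(b) If $4\mid q$, there is no frame of excess 1.

(c) If $4\mid q$, every frame of excess 2 has $\ell\ge q-1$.

*Proof.* By regularity and (1), $A$ commutes with $M$. For an eigenvalue $\theta$ of $M$, put $W_\theta=\ker(M-\theta I)\cap\mathbf1^\perp$. This space is $A$-invariant and is defined over $\mathbb Q(\theta)$. On it, $A^2=(q-\theta)I$. So the trace of $A$ on $W_\theta$ lies in $\mathbb Q(\theta)$ and is an integer multiple of $\sqrt{q-\theta}$. In particular,
$$\operatorname{tr}(A|_{W_\theta})=0\quad\text{unless }q-\theta\text{ is a square in }\mathbb Q(\theta).\tag{8}$$

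For excess 1, the graph $M$ is a perfect matching, with eigenvalues $\pm1$. Since its permutation matrix commutes with $A$, it is a fixed-point-free automorphism of order 2. So the looped vertices come in matched pairs. Also
$$\ell=\operatorname{tr}A=q+1+a\sqrt{q-1}$$
for some integer $a$. If $q-1$ is not a square, then $\ell=q+1$. Otherwise $\ell\equiv2\pmod{\sqrt{q-1}}$. This proves (a). If $4\mid q$, then $q-1$ is not a square, so $\ell=q+1$ is odd. This contradiction proves (b).

For (c), the graph $M$ is a union of cycles. Each eigenvalue has the form $\theta=\zeta+\zeta^{-1}$ with $\zeta$ a root of unity. Suppose $q-\theta=\alpha^2$ with $\alpha\in\mathbb Q(\theta)$. Then $\alpha$ is an algebraic integer, so $\alpha\in\mathbb Z[\zeta]$. We show that $\theta=0$.

*Case 1: the order of $\zeta$ is divisible by 4.* Here $\mathbb Z[\zeta]=\mathbb Z[\zeta^2]\oplus\zeta\mathbb Z[\zeta^2]$. Write $\alpha=a+b\zeta$ with $a,b\in\mathbb Z[\zeta^2]$. Comparing components gives $\theta=-2ab\zeta$. So $\theta/2$ is an algebraic integer with all conjugates in $(-1,1)$. Taking norms gives $\theta=0$.

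*Case 2: the order is not divisible by 4.* Write $\zeta=\pm\eta^2$ with $\eta$ of odd order, and put $\gamma=\eta+\eta^{-1}$. Then $\theta=\pm(\gamma^2-2)$, so $\alpha^2\equiv\gamma^2\pmod2$.

The prime 2 is unramified in $\mathbb Z[\eta]$, so $\mathbb Z[\eta]/(2)$ has no nonzero nilpotents. Hence $\alpha\equiv\gamma\pmod2$, and so $\alpha^2\equiv\gamma^2\pmod4$. Since $4\mid q$, we obtain
$$\theta+\gamma^2\equiv0\pmod4.$$
With the minus sign, this reads $2\equiv0\pmod4$, which is false. With the plus sign, it says that $(\theta+1)/2$ is an algebraic integer. Then $(\theta^2-1)/4$ is an algebraic integer with all conjugates in $[-\frac14,\frac34]$, so $\theta=\pm1$. But neither $q-1$ nor $q+1$ is a square. So Case 2 cannot occur.

By (8), only the eigenvector $\mathbf1$ contributes to $\operatorname{tr}(AM)$. Thus $\operatorname{tr}(AM)=2(q+1)$.

Suppose $N(u)$ contains no looped vertex. Then $u$ is not looped, and reversal pairs off the closed 3-walks at $u$. So $(A^3)_{uu}=q+1-(AM)_{uu}$ is even, which forces $(AM)_{uu}\ge1$. There are therefore at most $2(q+1)$ such vertices $u$. At most $\ell(q+1)$ vertices have a looped neighbour. Hence
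$$(\ell+2)(q+1)\ge q^2+q+3,$$
which gives $\ell\ge q-1$. ∎

## 6. Proofs of the main theorems

### Proof of Theorem 1

Let $q$ be large and admissible. Suppose $G$ is $C_4$-free, with $q^2+q+2$ vertices and at least $E_q+3$ edges. Then $r=1$ and $\phi\le2q-4$.

Apply Theorem 10. By (7), we have $j+c\le2$ and $s=1+j-c\ge0$. Lemma 13(b) excludes $s=1$. Three cases remain.

**Case $(j,c)=(2,0)$.** Here $s=3$, and (7) gives $\mu=o(q)$. Since $\pi$ is injective, Lemma 11 gives $G\subseteq H^\circ-Y$. As $|Y|=2$ and $\lambda(Y)\le2$, formula (6) gives $e(G)\le E_q+2$.

**Case $(j,c)=(1,0)$.** Here $s=2$, so $\ell\ge q-1$ by Lemma 13(c). Again (7) gives $\mu=o(q)$, and so $G\subseteq H^\circ-Y$. By (6),
$$e(G)\le E_q+(q+2)-(q+1)+1=E_q+2.$$

**Case $(j,c)=(0,1)$.** Here $s=0$, so $\ell\ge q+1$ and $\mu=o(q)$. The map $\pi$ is onto and identifies exactly two vertices $z',z''$. Their common image has at most $q+1$ incident edges. Label $z',z''$ so that at most $(q+1)/2$ of these edges are images of edges at $z''$ but not of edges at $z'$.

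Identify $G-z''$ with a graph on $V(H)$ through $\pi$. It misses at most $\mu+(q+1)/2$ edges of $H^\circ$. Lemma 11 gives $G-z''\subseteq H^\circ$, and Lemma 12 then gives $e(G)\le E_q+2$.

Each case is a contradiction, so the upper bound holds.

Now let $q=2^k$, and take a frame $H$ of excess 0 with $q+1$ loops. Let $a$ be looped, and let $x,y$ be distinct neighbours of $a$ in $H^\circ$. The unique common neighbour of $a$ and $x$ in $H$ is $a$ itself, so they have none in $H^\circ$. The same holds for $a$ and $y$.

Add to $H^\circ$ a new vertex $z$ adjacent to $a$ and $x$. The resulting graph is $C_4$-free and has $E_q+2$ edges, so it is extremal. Adding $zy$ creates exactly one 4-cycle, namely $z\,x\,a\,y$. Hence $h(q^2+q+2)=1$. ∎

### Proof of Theorem 2

Recall that distinct looped vertices are nonadjacent and that no looped vertex lies in a triangle. This gives
$$\lambda(Y)\le1,\ 2,\ 4,\ 5\qquad\text{for }|Y|=1,\ 2,\ 3,\ 4,$$
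respectively. For $|Y|=3$, equality requires a two-edge path with both ends looped. For $|Y|=4$, the possible edge counts $0,1,2,3,4$ allow at most $4,3,3,3,1$ loops. Three edges with three loops would require a star whose three leaves are looped; this is the only configuration with $\lambda(Y)=6$, and it is an exception to the displayed bound that we treat separately below. In particular, the bound $\lambda(Y)\le5$ holds whenever $|Y|=4$ and $Y$ contains at most two looped vertices.

Put $(\lambda_1,\lambda_2,\lambda_3)=(1,2,4)$. The claimed value is $E_q-i(q+1)+\lambda_i$.

For the lower bound, take a frame of excess 0 with $q+1$ loops. Delete one looped vertex, two looped vertices, or two looped vertices and their common neighbour. Formula (6) gives the three claimed values.

For the upper bound, let $G$ be extremal. Then $r=-i$, and the lower bound gives $\phi\le(i+1)q$. In Theorem 10 we have $j+c=i+s+2c$. So (7) forces $c=0$ and $s\in\{0,1\}$. It also gives $\mu=o(q)$, using $\ell\ge q+1$ when $s=0$. By Lemma 11,
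$$G\subseteq H^\circ-Y,\qquad|Y|=i+s.$$

If $s=0$, then (6) gives the claimed bound. If $s=1$, it gives
$$e(G)\le E_q-i(q+1)+\lambda(Y)-\ell/2.$$
Apply Lemma 13(a). If $\ell>\sqrt{q-1}$, we are done because $\lambda(Y)\le6$; this covers the exceptional star. Otherwise $\ell=2$ and the looped vertices have no common neighbour. Then $\lambda(Y)\le2,3,5$ for $i=1,2,3$, respectively. In each case $\lambda(Y)-\ell/2\le\lambda_i$. ∎

### Proof of Theorem 3

We may assume $\varepsilon<1$. Here $r=0$ and $\phi\le(3-2\varepsilon)q+1$. Theorem 10 gives $j+c\le2$, so $s=j-c\le2$. By Lemma 13 and Baer's theorem, $s\in\{0,2\}$ and $\ell\ge q-1$.

Returning to (7), we get $j+c\le1$. Since $j-c\in\{0,2\}$, this forces $j=c=s=0$. Then (7) gives $\mu\le(1-\varepsilon+o(1))q$, and Lemma 11 yields $G\subseteq H^\circ$. ∎

## References

1. R. Baer, Polarities in finite projective planes, *Bull. Amer. Math. Soc.* 52 (1946).
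2. W. G. Brown, On graphs that do not contain a Thomsen graph, *Canad. Math. Bull.* 9 (1966).
3. R. H. Bruck, Finite nets II: Uniqueness and imbedding, *Pacific J. Math.* 13 (1963).
4. J. Dybizbański, T. Dzido and S. Radziszowski, On some Zarankiewicz numbers and bipartite Ramsey numbers for quadrilateral, arXiv preprint (2013).
5. P. Erdős, Some of my favourite unsolved problems, in *A Tribute to Paul Erdős*, Cambridge University Press, 1990.
6. P. Erdős, A. Rényi and V. T. Sós, On a problem of graph theory, *Studia Sci. Math. Hungar.* 1 (1966).
7. P. Erdős and M. Simonovits, Cube-supersaturated graphs and related problems, in *Progress in Graph Theory*, Academic Press, 1984.
8. F. Firke, P. Kosek, E. Nash and J. Williford, Extremal graphs without 4-cycles, *J. Combin. Theory Ser. B* 103 (2013); arXiv:1201.4912.
9. Z. Füredi, On the number of edges of quadrilateral-free graphs, *J. Combin. Theory Ser. B* 68 (1996).
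10. J. He, J. Ma and T. Yang, Some exact results on 4-cycles: stability and supersaturation, *CSIAM Trans. Appl. Math.* 4 (2023), 74–128; arXiv:1912.00986.
11. J. Ma and T. Yang, Upper bounds on the extremal number of the 4-cycle, *Bull. London Math. Soc.* 55 (2023); arXiv:2107.11601.
12. K. Metsch, Improvement of Bruck's completion theorem, *Des. Codes Cryptogr.* 1 (1991).
13. P. Qiao and X. Zhan, On a problem of Erdős about graphs whose size is the Turán number plus one, arXiv:2001.11723.
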